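\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\dv}{\,\mathrm{d}v}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Area}{\operatorname{Area}}
\numberwithin{equation}{section}
\newtheorem{T}{Theorem}[section]
\newtheorem{TP}[T]{Proposition}
\newtheorem{TL}[T]{Lemma}
\newtheorem{TC}[T]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{TE}[T]{Example}

\begin{document}
\title{The Weyl functional on compact 4-orbifolds with torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact toric 4-orbifold has an invariant anti-self-dual metric only when its intersection form is negative-definite. We strengthen this obstruction to a lower bound for the $L^2$-norm of the self-dual Weyl curvature. The bound holds for every invariant metric and is computed from the weights of the action. When $b_+=1$ we show that the self-dual harmonic form of an invariant metric has no zeros, and we determine exactly when the bound is sharp. It follows that Kobayashi's conjecture for $S^2\times S^2$ holds for all metrics with 2-torus symmetry, and that the Hermitian Einstein metrics on toric del Pezzo surfaces are the unique invariant minimizers of the Weyl functional. It also follows that only finitely many torus actions on a closed simply-connected 4-manifold preserve an Einstein metric.
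\end{abstract}

\section{Introduction}

On an oriented 4-manifold the Weyl curvature splits as $W=W_++W_-$, and the integrals of $|W_\pm|^2$ depend only on the conformal class. For a closed manifold their difference is $12\pi^2$ times the signature $\tau$. Minimizing the \emph{Weyl functional} $\int|W|^2$ is therefore the same problem as minimizing $\int|W_+|^2$, and the anti-self-dual metrics are those for which the latter integral is zero.

In the presence of a 2-torus of symmetries, these metrics are completely understood. Joyce \cite{J95} constructed them explicitly. Fujiki \cite{F00} proved that there are no others on compact manifolds with positive Euler characteristic, and Wright \cite{W11} extended the classification to orbifolds. In particular, the intersection form must be negative-definite. These arguments use the twistor space, so they give no information about a metric with $W_+\neq0$. They leave open how small $W_+$ can be on the remaining toric orbifolds, and which metrics make it smallest.

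For example, the product of two unit spheres has $\int|W|^2=64\pi^2/3$, and Kobayashi \cite{K85} conjectured that no metric on $S^2\times S^2$ has a smaller value. Gursky \cite{G98} proved that
\begin{equation}\label{Eq: Gursky}
\int_M|W_+|^2\dv\;\geq\;\frac{4\pi^2}{3}(2\chi+3\tau)
\end{equation}
when $b_+>0$ and the Yamabe constant is positive. LeBrun \cite{L15} proved \eqref{Eq: Gursky} on del Pezzo surfaces for conformal classes of \emph{symplectic type}, meaning that the self-dual harmonic form has no zeros. He also obtained sharp bounds for torus invariant classes, again assuming symplectic type. Recent work on the Weyl functional includes \cite{MM25}, \cite{MM26} and \cite{Lai26}. Our results require neither a sign for the scalar curvature nor an assumption on harmonic forms.

By a \emph{toric 4-orbifold} we mean a compact oriented 4-orbifold with an effective 2-torus action that has fixed points, has no exceptional orbits, and has a disc as its orbit space. Every closed simply-connected 4-manifold with an effective 2-torus action is of this form \cite{OR70}. The edges of the disc determine invariant 2-spheres, whose orbifold classes we denote by $D_1,\dots,D_k$. Set
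$$\beta^2(M):=\max\Big\{\Big(\sum_{i=1}^k t_iD_i\Big)^2:\ |t_1|,\dots,|t_k|\leq1\Big\}.$$
This number can be read off from the weights of the action. It is zero precisely when the intersection form is negative-definite.

\begin{TheoremA}
Every invariant metric on a toric 4-orbifold $M$ satisfies
$$\int_M|W_+|^2\dv\;\geq\;\frac{4\pi^2}{3}\,\beta^2(M).$$
\end{TheoremA}

Thus, on a toric 4-orbifold with no invariant anti-self-dual metric, $\int|W_+|^2$ is bounded away from zero over all invariant metrics. In the smooth case the theorem has the following consequences. We identify actions that differ by a diffeomorphism and an automorphism of the torus.

\begin{TC}\label{Cor: smooth}
Let $M$ be a closed simply-connected oriented 4-manifold, and let $g$ be invariant under an effective 2-torus action.
\begin{enumerate}
\item If $b_+$ is odd, then \eqref{Eq: Gursky} holds. If $b_+$ is even, it holds with $2\chi+3\tau-4$ in place of $2\chi+3\tau$.
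\item We have $\int_M|W|^2\dv\geq\frac{16\pi^2}{3}\,b_2(M)$.
\item For each $C$, only finitely many manifolds $M$, and finitely many actions, admit such a metric with $\int_M|W|^2\dv\leq C$.
\item Only finitely many 2-torus actions on $M$ preserve an Einstein metric.
\end{enumerate}
\end{TC}

The symmetry cannot be omitted from (1), since \eqref{Eq: Gursky} fails for some metrics on the connected sum of sufficiently many copies of $S^2\times S^2$ \cite{L23}.

Our second theorem shows that LeBrun's hypothesis is automatic in the toric case.

\begin{TheoremB}
Let $M$ be a toric 4-orbifold with $b_+=1$. For every invariant metric, a non-trivial self-dual harmonic 2-form is nowhere zero. In particular, every invariant conformal class contains an invariant almost-K\"ahler metric.
\end{TheoremB}

\begin{TC}\label{Cor: del Pezzo}
\begin{enumerate}
\item A conformal class on $S^2\times S^2$ preserved by any effective 2-torus action satisfies $\int|W|^2\dv\geq64\pi^2/3$. Equality holds only for the product of two equal round spheres, up to diffeomorphism.
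\item On a toric del Pezzo surface, the invariant Hermitian Einstein metric minimizes the Weyl functional among all conformal classes invariant under the given action. Its conformal class is the only minimizer, up to diffeomorphism.
\end{enumerate}
\end{TC}

Part (2) includes the Page metric and the Chen--LeBrun--Weber metric, which are not K\"ahler.

When $b_+=1$, the weights $u_1,\dots,u_k$ of the action span a complete fan. Let $Q$ be their convex hull, and let
$$Q^\circ:=\{y:\ \langle y,u_i\rangle\geq-1\text{ for all }i\}.$$
Areas are normalized by the lattice.

\begin{TheoremC}
Let $M$ be a toric 4-orbifold with $b_+=1$. The infimum over invariant metrics satisfies
$$\inf\int_M|W_+|^2\dv\;\geq\;\frac{8\pi^2}{3}\Area(Q^\circ),$$
with equality if and only if the barycentre of $Q^\circ$ is the origin. In that case the infimum is attained if and only if every $u_i$ is a vertex of $Q$, and the minimizers are the metrics conformal to an invariant K\"ahler--Einstein metric.
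\end{TheoremC}

This gives the exact infimum for infinitely many smooth toric surfaces, including all those with a centrally symmetric fan. The minimizing sequences are built from the anti-self-dual orbifolds classified in \cite{W11}. We do not determine the infimum for every action, and we prove nothing about metrics whose symmetry group is only a circle or finite.

The pointwise inequality that we use comes from LeBrun's argument in \cite{L15}, and the definition of $\beta^2$ imitates his convex hull of monopole classes \cite{L09}. He integrated across non-degenerate zeros of harmonic forms in \cite{L19}, and toric forms with zeros were studied by Gay and Symington \cite{GS09}. The new ingredient in Theorem A is that the torus supplies a single section of $\Lambda^+$ that is orthogonal to every self-dual harmonic form. Its zeros count positively for all of them, however degenerate the forms may be. The proof of Theorem B is modelled on the Rad\'o--Kneser--Choquet theorem for planar harmonic maps.

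Section \ref{Sec: toric} collects the topology of toric 4-orbifolds. In Section \ref{Sec: forms} we study the anticanonical bundle of a harmonic form away from its zeros, and in Section \ref{Sec: A} we prove Theorem A. Section \ref{Sec: B} establishes a maximum principle for moment maps and deduces Theorem B. Theorem C is proved in Section \ref{Sec: C}.

\section{Toric 4-orbifolds}\label{Sec: toric}

\subsection{The weights}\label{Sub: weights}
We use the description of torus actions in \cite{OR70} and \cite{HS91}, with the notation of \cite{W11}. Write the torus as $F=\f/\Lambda$ and the orbit space as $N$. Elements of $\f$ are identified with the vector fields they generate.

The corners of $N$ are the fixed points $x_1,\dots,x_k$, in cyclic order. The edge from $x_i$ to $x_{i+1}$ is the image of a 2-sphere $B_i$, and $F$ acts freely away from these spheres. The generic orbifold group along $B_i$ is cyclic, of order $p_i$ say. The \emph{weight} $u_i\in\Lambda$ is $p_i$ times a primitive generator of the stabilizer of $B_i$. Its flow turns the normal plane of $B_i$ once in unit time in an orbifold chart. The cyclic list of weights determines $M$ up to equivariant diffeomorphism, and any list with consecutive terms linearly independent occurs.

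At $x_i$ there is an orbifold chart with coordinates $(z_1,z_2)\in\C^2$ in which the flow of $au_{i-1}+bu_i$ is
\begin{equation}\label{Eq: chart}
(z_1,z_2)\mapsto(e^{2\pi\mathrm{i}at}z_1,\ e^{2\pi\mathrm{i}bt}z_2).
\end{equation}
Changing the sign of a weight conjugates one coordinate. Starting from $u_1$, we can therefore choose the signs successively so that each of these charts induces the orientation of $M$. Continuing around $\partial N$ defines $u_i$ for all $i\in\Z$.

The free part of $M$ is the product of $F$ with the interior of $N$. Hence the determinants $\Delta_i:=\det(u_{i-1},u_i)$ all have the same sign, which we take to be positive. Here $\det$ is normalized so that $\Lambda$ has covolume one. The vectors $u_i$ then turn anticlockwise, through an angle less than $\pi$ at each step. After $k$ steps they have turned through $n\pi$ for some integer $n\geq1$, and $u_{i+k}=(-1)^nu_i$.

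\subsection{The intersection form}
Orient $B_i$ so that $u_i$ turns its normal plane positively, and put $D_i:=B_i/p_i$. Then $D_{i+k}=(-1)^nD_i$. We identify $H_2(M,\R)$ with $H^2(M,\R)$. This space is spanned by the $D_i$, and $H^1(M,\R)=0$. The corner $x_i$ contributes $1/\Delta_i$ to $D_{i-1}\cdot D_i$, and
\begin{equation}\label{Eq: self}
D_i^2=-\frac{\det(u_{i-1},u_{i+1})}{\Delta_i\Delta_{i+1}};
\end{equation}
see for instance \cite{CS06}. Since the $D_i$ span, $\beta^2(M)>0$ if and only if $b_+>0$.

Fix a Euclidean metric on $\f$ compatible with $\det$, and let $\phi_i$ be the increasing sequence of arguments of the $u_i$. Given $h_1,\dots,h_k\in\R$, let $h$ be the continuous function with
$$h(\phi+n\pi)=(-1)^nh(\phi),\qquad h(\phi_i)=h_i/|u_i|,$$
that solves $h''+h=0$ between consecutive $\phi_i$. On an interval of length $\theta$ with boundary values $A$ and $B$, such a solution satisfies
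$$\int(h^2-h'^2)=\frac{2AB-(A^2+B^2)\cos\theta}{\sin\theta}.$$
Summing over the intervals and comparing with \eqref{Eq: self} gives
\begin{equation}\label{Eq: area}
\Big(\sum_{i=1}^k h_iD_i\Big)^2=\int_0^{n\pi}(h^2-h'^2)\,\dd\phi .
\end{equation}
The next lemma is the familiar computation of the index of the area form on polygons; compare \cite{BG92}.

\begin{TL}\label{Lem: index}
We have $b_+(M)=n-1$.
\end{TL}
\begin{proof}
Consider the right side of \eqref{Eq: area} on all $H^1$ functions with the stated periodicity. The Fourier modes are $e^{\mathrm{i}m\phi/n}$ with $m\equiv n \pmod 2$. The form is positive on those with $|m|<n$ and non-positive on the rest, so its positive index is $n-1$.

The function space is the direct sum of the piecewise solutions and the functions vanishing at every $\phi_i$. These summands are orthogonal for the form. The form is negative-definite on the second summand, because each interval is shorter than $\pi$. So the positive index on the first summand is $n-1$.
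\end{proof}

In particular, $b_+=1$ precisely when the weights span a complete fan.

\section{Self-dual harmonic forms}\label{Sec: forms}

\subsection{The anticanonical bundle}
Our conventions are those of \cite{L15}, except that $\Delta=\operatorname{div}\operatorname{grad}$. A K\"ahler form has length $\sqrt2$. The curvature operator $\mathcal R$ has $\Lambda^+$-block $W_++s/12$, where $s$ is the scalar curvature. Since $W_+$ is trace-free, every unit vector $e\in\Lambda^+$ satisfies
\begin{equation}\label{Eq: eigen}
W_+(e,e)\leq\sqrt{2/3}\;|W_+| .
\end{equation}

Fix an invariant metric on $M$. Let $\omega\not\equiv0$ be a self-dual harmonic form, and let $Z$ be its zero set. On $M\setminus Z$ put $e:=\omega/|\omega|$, and let $J$ be the almost complex structure with fundamental form $\sqrt2\,e$.

Taking real parts identifies the anticanonical bundle $K^{-1}=\Lambda^2T^{1,0}$ with the plane bundle $e^\perp\subset\Lambda^+$. It inherits a connection from $\Lambda^+$. Let $\rho$ be the curvature of this connection, normalized to represent $2\pi c_1$. The Gauss equation for $e^\perp$ reads
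\begin{equation}\label{Eq: Gauss}
\rho=\sqrt2\,\mathcal R(e)+\kappa,\qquad \kappa(X,Y)=\pm\langle e,\nabla_Xe\times\nabla_Ye\rangle .
\end{equation}
For a K\"ahler metric, $\rho$ is the Ricci form. We will not need the sign of $\kappa$.

\begin{TL}\label{Lem: pointwise}
On $M\setminus Z$,
$$\rho\wedge\omega\;\leq\;\Big(\sqrt3\,|W_+||\omega|+\tfrac{\sqrt2}{4}\,\Delta|\omega|\Big)\dv .$$
\end{TL}
\begin{proof}
Choose an orthonormal frame with $\sqrt2\,e=E^1\wedge E^2+E^3\wedge E^4$. Then
$$\sqrt2\,\langle\kappa,e\rangle=\kappa(E_1,E_2)+\kappa(E_3,E_4)\leq\tfrac12|\nabla e|^2 .$$
So \eqref{Eq: Gauss} gives
\begin{equation}\label{Eq: first}
\rho\wedge\omega\leq\sqrt2\,|\omega|\Big(W_+(e,e)+\frac{s}{12}+\frac14|\nabla e|^2\Big)\dv .
\end{equation}
The Weitzenb\"ock formula is $\nabla^*\nabla\omega=2W_+(\omega)-\frac s3\omega$. Its inner product with $e$ is
$$-\Delta|\omega|+|\omega||\nabla e|^2=2|\omega|\,W_+(e,e)-\frac s3|\omega| .$$
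Use this to eliminate $s$ from \eqref{Eq: first}. The terms in $|\nabla e|^2$ cancel, leaving
$$\rho\wedge\omega\leq\sqrt2\,\Big(\tfrac32|\omega|\,W_+(e,e)+\tfrac14\Delta|\omega|\Big)\dv .$$
Now apply \eqref{Eq: eigen}.
\end{proof}

\subsection{A section defined by the torus}\label{Sub: section}
The connected group $F$ acts trivially on cohomology, so it preserves $\omega$. Let $\xi_1,\xi_2$ be a basis of $\f$. Since $\omega$ is closed and invariant, the function $\omega(\xi_1,\xi_2)$ is constant. It vanishes at a fixed point, so
\begin{equation}\label{Eq: Lagrangian}
\omega(\xi_1,\xi_2)=0 .
\end{equation}
Therefore the section
$$\sigma:=(\xi_1\wedge\xi_2)^+$$
of $\Lambda^+$, which does not depend on $\omega$, lies in $e^\perp$. As a section of $K^{-1}$, it is a constant multiple of $\xi_1^{1,0}\wedge\xi_2^{1,0}$. We have $|\sigma|=|\xi_1\wedge\xi_2|/\sqrt2$, so $\sigma$ vanishes exactly on $B:=\bigcup B_i$.

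In the chart \eqref{Eq: chart}, $|\sigma|$ is comparable to $|z_1||z_2|$, and $|\nabla\sigma|\leq C(|z_1|+|z_2|)$. Hence
\begin{equation}\label{Eq: log}
|\nabla\sigma|/|\sigma|\leq C\big(|z_1|^{-1}+|z_2|^{-1}\big).
\end{equation}
Near any other point of $B$, this quotient is at most a constant times the reciprocal of the distance to $B$. So $|\nabla\sigma|/|\sigma|$ is integrable on $M$.

Write $\hat\sigma:=\sigma/|\sigma|$. The connection form of $K^{-1}$ in the frame $\hat\sigma$ is, up to a fixed sign,
\begin{equation}\label{Eq: alpha}
\alpha=\langle\nabla\hat\sigma,\ e\times\hat\sigma\rangle,\qquad\text{and so}\qquad|\alpha|\leq|\nabla\sigma|/|\sigma| .
\end{equation}

\begin{TL}\label{Lem: residue}
Each $B_i\setminus Z$ is $J$-holomorphic, and so $\omega$ restricts to an area form on it. Orient it by this form. Then every smooth 2-form $\psi$ with compact support in $M\setminus Z$ satisfies
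$$\int_M\rho\wedge\psi=2\pi\sum_{i=1}^k\frac1{p_i}\int_{B_i\setminus Z}\psi\;\pm\int_M\alpha\wedge\dd\psi .$$
\end{TL}
\begin{proof}
Work in an orbifold chart at a point $p\in B_i\setminus Z$. The flow of $u_i$ fixes the tangent plane of $B_i$ and turns the normal plane $\nu$. It acts on $\Lambda^+_p$ by rotation about the line spanned by the sum of the two area forms. The invariant vector $e$ must lie on this line. Hence both planes are $J$-complex, and the derivative of the vector field $u_i$ along $\nu$ is $\pm2\pi J$.

Suppose that $p$ is not a fixed point. A change of basis in $\f$ multiplies $\sigma$ by a real constant, so we may take $\xi_1=u_i$. Then $\xi_2(p)$ is non-zero and tangent to $B_i$. Up to a constant, the derivative of $\sigma$ along $\nu$ is
$$v\mapsto(Jv)^{1,0}\wedge\xi_2^{1,0}(p).$$
This is a complex-linear isomorphism from $\nu$ to $K^{-1}_p$. Thus $\sigma$ vanishes transversally, with multiplicity $+1$, along $B_i$ with its $J$-orientation.

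Away from the fixed points, the formula is now the usual one for a section with transverse zeros: $\rho=\pm\dd\alpha$ off $B$, and Stokes' theorem applies outside shrinking tubes about $B$. The factor $1/p_i$ arises from integrating in orbifold charts. Finally, cutting off $\psi$ in a ball of radius $\delta$ about a fixed point changes each term by $O(\delta^2)$, by \eqref{Eq: log}.
\end{proof}

The orientation in this lemma may reverse on crossing a zero of $\omega$. This is why the classes $D_i$ can be given arbitrary signs in Theorem A.

\section{The proof of Theorem A}\label{Sec: A}

\subsection{Integrating across the zeros}

\begin{TP}\label{Prop: main}
For any invariant metric on $M$, every self-dual harmonic form $\omega$ satisfies
$$\int_M|W_+||\omega|\dv\;\geq\;\frac{2\pi}{\sqrt3}\sum_{i=1}^k\big|[\omega]\cdot D_i\big| .$$
\end{TP}
\begin{proof}
We may assume that $\omega\not\equiv0$. Choose a smooth non-decreasing function $\eta$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $\eta_\epsilon:=\eta(|\omega|/\epsilon)$. This is a smooth function with compact support in $M\setminus Z$, and
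$$\int_M\eta_\epsilon\,\Delta|\omega|\dv=-\frac1\epsilon\int_M\eta'(|\omega|/\epsilon)\,\big|\nabla|\omega|\big|^2\dv\leq0 .$$
Multiplying Lemma \ref{Lem: pointwise} by $\eta_\epsilon$ and integrating therefore gives
\begin{equation}\label{Eq: upper}
\int_M\eta_\epsilon\,\rho\wedge\omega\leq\sqrt3\int_M|W_+||\omega|\dv .
\end{equation}

We evaluate the left side using Lemma \ref{Lem: residue} with $\psi=\eta_\epsilon\omega$. Since $\omega$ is closed, $\dd\psi=\dd\eta_\epsilon\wedge\omega$. This form is supported in $\{\epsilon\leq|\omega|\leq2\epsilon\}$. On that set it is bounded by $C|\nabla\omega|$, with $C$ independent of $\epsilon$. By \eqref{Eq: alpha},
$$\Big|\int_M\alpha\wedge\dd\psi\Big|\leq C'\int_{\{\epsilon\leq|\omega|\leq2\epsilon\}}\frac{|\nabla\sigma|}{|\sigma|}\dv .$$
The integrand is integrable on $M$, and the indicator functions of these sets tend to zero at every point. So the right side tends to zero with $\epsilon$. No information about the structure of $Z$ is needed here.

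The remaining terms in Lemma \ref{Lem: residue} have non-negative integrands. Letting $\epsilon\to0$, we obtain
$$\lim_{\epsilon\to0}\int_M\eta_\epsilon\,\rho\wedge\omega=2\pi\sum_{i=1}^k\frac1{p_i}\int_{B_i}\big|\omega|_{B_i}\big|\;\geq\;2\pi\sum_{i=1}^k\big|[\omega]\cdot D_i\big| .$$
Together with \eqref{Eq: upper}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $a=\sum t_iD_i$ with $|t_i|\leq1$. Decompose its harmonic representative into self-dual and anti-self-dual parts $a^++a^-$. Take $\omega=a^+$, so that
$$\|\omega\|_{L^2}^2=[\omega]\cdot a\leq\sum_i\big|[\omega]\cdot D_i\big| .$$
Proposition \ref{Prop: main} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Eq: aplus}
\int_M|W_+|^2\dv\;\geq\;\frac{4\pi^2}{3}\,(a^+)^2\;\geq\;\frac{4\pi^2}{3}\,a^2 .
\end{equation}
Maximizing over $a$ completes the proof.
\end{proof}

\subsection{The smooth case}

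\begin{proof}[Proof of Corollary \ref{Cor: smooth}]
For a manifold, every $p_i$ and $\Delta_i$ is $1$, and $\chi=k$. Moreover $\sum D_i^2=3\tau$; see \cite{M81}. Since $D_{k+1}=(-1)^nD_1$,
$$\Big(\sum_{i=1}^kD_i\Big)^2=3\tau+2(k-1)+2(-1)^n .$$
By Lemma \ref{Lem: index}, this equals $2\chi+3\tau$ when $b_+$ is odd, and $2\chi+3\tau-4$ when $b_+$ is even. So (1) follows from Theorem A. Adding the inequalities for the two orientations gives
$$\int_M|W|^2\dv\geq\frac{4\pi^2}{3}(4\chi-8)=\frac{16\pi^2}{3}\,b_2,$$
which is (2).

Now suppose that $\int|W|^2\leq C$. Then $k$ is bounded, by (2). Taking $a=D_i$ in \eqref{Eq: aplus}, for both orientations, gives $|D_i^2|\leq3C/4\pi^2$. The relation
$$u_{i-1}+u_{i+1}=-(D_i^2)\,u_i$$
recovers the weights from the integers $D_i^2$, up to an automorphism of $\Lambda$. This proves (3).

For an Einstein metric, the Gauss--Bonnet formula gives $\int|W|^2\leq8\pi^2\chi$. So (4) follows from (3).
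\end{proof}

\subsection{An example}
The weights $(1,0)$, $(0,1)$, $(-1,j)$, $(0,-1)$ define the $j$th Hirzebruch surface. It is diffeomorphic to $S^2\times S^2$ when $j$ is even, and to $\cp^2\#\overline{\cp}^2$ when $j$ is odd. Thus each of these manifolds has infinitely many torus actions.

The self-intersections are $0,-j,0,j$. For $j\geq2$, the class $a=D_1+\frac2jD_2+D_3+D_4$ shows that
$$\beta^2\geq(j+2)^2/j .$$
On the other hand, an Einstein metric on a closed 4-manifold satisfies
$$\int_M\Big(2|W_+|^2+\frac{s^2}{24}\Big)\dv=4\pi^2(2\chi+3\tau).$$
So Theorem A shows that an invariant Einstein metric can exist only if
$$\beta^2\leq\tfrac32(2\chi+3\tau).$$
For Hirzebruch surfaces the right side is $12$. Hence none of the actions with $j\geq8$ preserves an Einstein metric, although both underlying manifolds are Einstein.

\section{The moment map}\label{Sec: B}

\subsection{A maximum principle}
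We keep the notation of Section \ref{Sec: forms}. For $\xi\in\f$, the form $\iota_\xi\omega$ is closed, and hence exact. So there is a map $\mu:M\to\f^*$ whose components $\mu_\xi:=\langle\mu,\xi\rangle$ satisfy
$$\dd\mu_\xi=-\iota_\xi\omega .$$
By \eqref{Eq: Lagrangian}, $\mu$ descends to $N$.

A self-dual 2-form is non-degenerate wherever it is non-zero. Thus $\mu_\xi$ is non-constant for $\xi\neq0$. We will also use the strong unique continuation theorem \cite{AKS62}: a closed and coclosed form on a connected Riemannian manifold cannot vanish to infinite order at a point unless it is identically zero.

\begin{TL}\label{Lem: maximum}
Let $\xi\in\f$ be non-zero. If $\mu_\xi$ has a local maximum or minimum at $p$, not necessarily strict, then $\xi(p)=0$ and $\omega(p)\neq0$.
\end{TL}
\begin{proof}
Use normal coordinates $x$ in an orbifold chart centred at $p$. Let $\omega_d$ be the first non-zero Taylor term of $\omega$, with coefficients homogeneous of degree $d\geq0$. It is closed, and self-dual for the Euclidean metric. So it is coclosed, and its coefficients are harmonic polynomials.

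Let $X$ be the first non-zero Taylor term of the Killing field $\xi$. It has degree $m=0$ if $\xi(p)\neq0$, and degree $m=1$ otherwise. The 1-form $\iota_X\omega_d$ is not identically zero, because $\omega_d$ is non-degenerate on a dense set. Therefore the first Taylor term of $\mu_\xi-\mu_\xi(p)$ is the non-zero homogeneous polynomial
$$q(x)=-\frac{\omega_d(X,x)}{d+m+1}.$$

Since $\omega_d$ is coclosed, the divergence theorem gives
$$\int_{|x|=1}\omega_d(X,x)=\int_{|x|\leq1}\ \sum_{j=1}^4\omega_d(\partial_jX,\partial_j).$$
If $m=0$, the integrand on the right is zero. If $m=1$ and $d\geq1$, it is a harmonic polynomial that vanishes at the origin, so its integral is again zero. In either case $q$ has mean zero on the unit sphere. It therefore takes both signs, and $p$ is not a local extremum. The only remaining case is $m=1$ and $d=0$.
\end{proof}

\subsection{The boundary of the orbit space}
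From now on we assume that $b_+=1$. By Lemma \ref{Lem: index}, the open cones
$$C_i:=\{au_{i-1}+bu_i:\ a,b>0\},\qquad i=1,\dots,k,$$
are disjoint, and their closures cover $\f$.

\begin{TL}\label{Lem: boundary}
The form $\omega$ has no zeros on $B$. After replacing $\omega$ by $-\omega$ if necessary, $\mu$ maps $N$ into a convex polygon $P$ whose sides have inward normals $u_1,\dots,u_k$. It maps $\partial N$ homeomorphically onto $\partial P$, and maps the interior of $N$ to the interior of $P$.
\end{TL}
\begin{proof}
Choose the chart \eqref{Eq: chart} so that the metric is Euclidean at $x_i$. By invariance, $\omega(x_i)$ is a multiple $c_i$ of the standard K\"ahler form. For $\xi=au_{i-1}+bu_i$, we then have
\begin{equation}\label{Eq: Hessian}
\mu_\xi=\mu_\xi(x_i)+\pi c_i\big(a|z_1|^2+b|z_2|^2\big)+O(|z|^3).
\end{equation}

Call $\xi$ \emph{generic} if it is not a multiple of any weight. The zeros of a generic $\xi$ are exactly the fixed points. By Lemma \ref{Lem: maximum} and \eqref{Eq: Hessian}, a local extremum of $\mu_\xi$ can then occur only at a point $x_i$ for which $c_i\neq0$ and $\xi\in C_i\cup(-C_i)$.

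Exactly two indices satisfy the last condition. As $\mu_\xi$ is non-constant, one of the corresponding points is its global minimum and the other is its global maximum. Every cone $C_i$ contains generic vectors, so every $c_i$ is non-zero. Moreover, for generic $\xi\in C_i$, the point $x_i$ is the global minimum of $\mu_\xi$ if $c_i>0$, and the global maximum if $c_i<0$. By continuity, $x_i$ is an extremum of the same kind for all $\xi$ in the closure of $C_i$.

The weight $u_i$ lies in the closures of both $C_i$ and $C_{i+1}$. The function $\mu_{u_i}$ is constant on $B_i$, which contains $x_i$ and $x_{i+1}$. If $c_i$ and $c_{i+1}$ had opposite signs, its maximum and minimum would be equal, which is impossible. So all the $c_i$ have the same sign, and we may assume that they are positive.

It follows that $\mu_{u_i}$ takes its minimum value, say $-h_i$, at every point of $B_i$. By Lemma \ref{Lem: maximum}, $\omega$ has no zeros on $B_i$, and this minimum is not attained on a free orbit. Hence $\mu$ maps $N$ into
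$$P:=\{y\in\f^*:\ \langle y,u_i\rangle\geq-h_i\text{ for all }i\},$$
and it maps the interior of $N$ to the interior of $P$.

By Lemma \ref{Lem: residue}, $\omega$ is an area form on $B_i$. So $\mu$ is strictly monotone along the $i$th edge of $N$, which it maps into the line $\langle y,u_i\rangle=-h_i$. Each end of this edge maps to a point of $P$ that also lies on an adjacent line, and this point is a vertex of $P$. Thus the edge is mapped homeomorphically onto the whole $i$th side.
\end{proof}

\subsection{The principal orbits}

\begin{proof}[Proof of Theorem B]
It remains to exclude zeros on free orbits. By \eqref{Eq: Lagrangian},
$$\dd\mu_{\xi_1}\wedge\dd\mu_{\xi_2}=\pm\tfrac12\,\iota_{\xi_1}\iota_{\xi_2}(\omega\wedge\omega),$$
with a fixed sign. Since $\omega\wedge\omega=|\omega|^2\dv$, the Jacobian of $\mu$ does not change sign in the interior of $N$. By Lemma \ref{Lem: boundary}, the map $\mu:N\to P$ has degree $\pm1$. Hence every regular value in the interior of $P$ has exactly one preimage.

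Suppose that $\omega$ vanishes to order $d\geq1$ at a point $p$ of a free orbit. Choose $\xi_1,\xi_2$ to be orthonormal at $p$, and choose a slice orthogonal to the orbit at $p$. We obtain coordinates $(x,y,\theta_1,\theta_2)$ centred at $p$, with $\xi_j=\partial/\partial\theta_j$, in which the metric is Euclidean at $p$. The coefficients of $\omega$ do not depend on $\theta_1$ or $\theta_2$.

By \eqref{Eq: Lagrangian}, the leading term $\omega_d$ has no $\dd\theta_1\wedge\dd\theta_2$ component. By self-duality, it has no $\dd x\wedge\dd y$ component either. Therefore
$$\omega_d=\dd q_1\wedge\dd\theta_1+\dd q_2\wedge\dd\theta_2,$$
where $(q_1,q_2)$ is the leading term of $\mu-\mu(p)$. Self-duality of this form is the system of Cauchy--Riemann equations for $q_1+\mathrm{i}q_2$, with respect to one of the coordinates $z=x\pm\mathrm{i}y$. So, identifying $\f^*$ with $\C$,
$$\mu-\mu(p)=cz^{d+1}+O(|z|^{d+2}),\qquad c\neq0 .$$
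A small circle about $z=0$ is thus mapped to a curve that winds $d+1$ times about $\mu(p)$. Regular values near $\mu(p)$ exist by Sard's theorem, and each has at least $d+1\geq2$ preimages. This is a contradiction.

Hence $\omega$ is nowhere zero. Multiplying the metric by $|\omega|/\sqrt2$ gives an invariant almost-K\"ahler metric with fundamental form $\omega$.
\end{proof}

\subsection{Del Pezzo surfaces}
We use the following results of LeBrun \cite[Theorems B and C]{L15}.
\begin{enumerate}
\item On the oriented 4-manifold underlying a del Pezzo surface, every conformal class of symplectic type satisfies \eqref{Eq: Gursky}. Equality holds if and only if the class contains a K\"ahler--Einstein metric.
\item On a toric del Pezzo surface, the conformal class of an invariant Hermitian Einstein metric minimizes the Weyl functional among invariant classes of symplectic type. Up to diffeomorphism, it is the unique such minimizer.
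\end{enumerate}

\begin{proof}[Proof of Corollary \ref{Cor: del Pezzo}]
Averaging over $F$ shows that an invariant conformal class contains an invariant metric. All the manifolds concerned are simply-connected and have $b_+=1$. By Theorem B, every invariant class is therefore of symplectic type, and LeBrun's results apply to it. This proves (2).

On $S^2\times S^2$ we have $2\chi+3\tau=8$ and $\int|W|^2=2\int|W_+|^2$, which gives the inequality in (1). The only del Pezzo surface diffeomorphic to $S^2\times S^2$ is $\cp^1\times\cp^1$. Its K\"ahler--Einstein metric is the product metric, up to scaling and automorphisms. This gives the case of equality.
\end{proof}

\section{The proof of Theorem C}\label{Sec: C}

\subsection{The lower bound}
Put $A:=\Area(Q^\circ)$, and define
$$t_i:=-\min_{y\in Q^\circ}\langle y,u_i\rangle\in(0,1],\qquad a:=\sum_it_iD_i .$$
For this class, the function $h$ in \eqref{Eq: area} is the support function of $-Q^\circ$. Hence $a^2=2A$, and \eqref{Eq: aplus} gives the inequality in Theorem C.

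Let $\lambda$ be the measure on a side with normal $u_i$ for which $|\dd u_i\wedge\dd\lambda|$ is the area element. Then $a\cdot D_i$ is the $\lambda$-length of the corresponding side of $Q^\circ$. It is positive precisely when $u_i$ is a vertex of $Q$, and in that case $t_i=1$.

By Theorem B, we may assume that any given invariant metric is almost-K\"ahler, with moment polygon $P$ as in Lemma \ref{Lem: boundary}. Then $[\omega]=\sum h_iD_i$, and $[\omega]\cdot D_i>0$ for every $i$. The moment map sends $\dv$ to the area measure on $P$, and it sends the measure defined by $\omega$ on $D_i$ to $\lambda$. For an almost-K\"ahler metric, Lemma \ref{Lem: pointwise} has the sharper form
\begin{equation}\label{Eq: AK}
\rho\wedge\omega=\big(3W_+(e,e)-|\nabla e|^2\big)\dv\;\leq\;\sqrt6\,|W_+|\dv ;
\end{equation}
see \cite[proof of Lemma 1]{L15}.

The next lemma follows from a formula of Lejmi \cite{Le10}, which was used for the same purpose in \cite{L15}. We include a proof that covers orbifolds.

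\begin{TL}\label{Lem: weighted}
If $f$ is a positive affine function on $P$, then
$$\int_M|W_+|^2\dv\;\geq\;\frac{2\pi^2}{3}\,\frac{\big(\int_{\partial P}f\,\dd\lambda\big)^2}{\int_Pf^2}.$$
\end{TL}
\begin{proof}
Regard $f$ as a function on $M$, so that $\dd f=-\iota_\xi\omega$ for some $\xi\in\f$. We apply Lemma \ref{Lem: residue} with $\psi=f\omega$. The last term involves
$$\alpha\wedge\dd f\wedge\omega=-\tfrac12\,\alpha(\xi)\,\omega\wedge\omega .$$

Since $\hat\sigma$ is invariant under the Killing field $\xi$, we have $\nabla_\xi\hat\sigma=v\times\hat\sigma$, where $v$ is a universal multiple of $(\dd\xi^\flat)^+$. So $\alpha(\xi)=\langle v,e\rangle$. As $|\omega|$ is constant, $\alpha(\xi)\,\omega\wedge\omega$ is a constant multiple of the exact form $\dd\xi^\flat\wedge\omega$. Its integral vanishes, and therefore
$$2\pi\int_{\partial P}f\,\dd\lambda=\int_Mf\rho\wedge\omega\leq\sqrt6\int_Mf|W_+|\dv .$$
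The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{TL}\label{Lem: necessary}
If the infimum equals $8\pi^2A/3$, then the barycentre $b$ of $Q^\circ$ is the origin. If it is also attained, then every $u_i$ is a vertex of $Q$, and each minimizer is conformal to a K\"ahler--Einstein metric.
\end{TL}
\begin{proof}
Take a minimizing sequence of almost-K\"ahler metrics, scaled so that $[\omega_j]^2=a^2$. We have $a\cdot[\omega_j]>0$ and $(a^+)^2=(a\cdot[\omega_j])^2/[\omega_j]^2$. By \eqref{Eq: aplus}, it follows that $a\cdot[\omega_j]\to a^2$. The intersection form is Lorentzian, so $[\omega_j]\to a$. After translations, the moment polygons and their boundary measures therefore converge to those of $Q^\circ$.

Let $\ell$ be a linear function, and put $f=1+\epsilon\ell$ with $\epsilon$ small. Every side of $Q^\circ$ of positive length lies on a line $\langle y,u_i\rangle=-1$. The divergence theorem, applied to the vector field $fy$, gives
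$$\int_{\partial Q^\circ}f\,\dd\lambda=A\big(2+3\epsilon\ell(b)\big).$$
We also have
$$\int_{Q^\circ}f^2=A\big(1+2\epsilon\ell(b)\big)+O(\epsilon^2).$$
Passing to the limit in Lemma \ref{Lem: weighted} shows that the infimum is at least
$$\frac{8\pi^2}{3}A\big(1+\epsilon\ell(b)+O(\epsilon^2)\big).$$
Hence $\ell(b)=0$ for every $\ell$, and so $b=0$.

If the infimum is attained, the same argument gives $[\omega]=a$ for a suitably scaled minimizer. So $a\cdot D_i>0$ for all $i$. Thus every $u_i$ is a vertex of $Q$, and $[\omega]=\sum D_i=c_1$.

Equality now holds in Lemma \ref{Lem: weighted} with $f=1$. By \eqref{Eq: AK} this forces $\nabla e=0$, so the metric is K\"ahler. Equality in the Cauchy--Schwarz inequality makes $|W_+|$ constant, and with it the scalar curvature. A K\"ahler metric of constant scalar curvature in the class $c_1$ is Einstein.
\end{proof}

\subsection{Minimizing sequences}
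For the converse we use two existence theorems.
\begin{enumerate}
\item A toric 4-orbifold with negative-definite intersection form has an invariant anti-self-dual metric \cite{J95}, \cite{CS04}, \cite{W11}.
\item Suppose that the weights of a toric 4-orbifold with $b_+=1$ are the vertices of $Q$, and that $Q^\circ$ has barycentre zero. Then it has an invariant K\"ahler--Einstein metric. This is due to Wang and Zhu \cite{WZ04} for manifolds; for orbifolds see \cite{SZ12} and \cite{Leg16}.
\end{enumerate}

\begin{proof}[Completion of the proof of Theorem C]
Suppose that $b=0$. Let $M'$ be the toric 4-orbifold whose weights are the vertices of $Q$. Its K\"ahler--Einstein metric satisfies
$$\int_{M'}|W_+|^2\dv=\frac1{24}\int_{M'}s^2\dv=\frac{4\pi^2}{3}c_1^2(M')=\frac{8\pi^2}{3}A .$$
If every $u_i$ is a vertex of $Q$, then $M=M'$ and the infimum is attained.

Otherwise, let $u_r$ and $u_t$ be consecutive vertices of $Q$ with $t>r+1$. Let $M''$ be the toric 4-orbifold with weights $u_r,u_{r+1},\dots,u_t$. With the sign convention of Subsection \ref{Sub: weights}, the next weight in this list is $-u_r$, so the total turning angle is $\pi$. By Lemma \ref{Lem: index}, $M''$ is negative-definite. It therefore has an invariant anti-self-dual metric.

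Consider the fixed point of $M'$ with weights $(u_r,u_t)$, and the fixed point of $M''$ with weights $(u_t,-u_r)$. Their charts are equivariantly isomorphic, with opposite orientations. So we can form the equivariant connected sum at these points. Its weights are those of $M'$ with $u_{r+1},\dots,u_{t-1}$ inserted. Doing this at each such pair of vertices produces $M$.

It remains to estimate the Weyl curvature, which we do as in Kobayashi's connected sum inequality \cite{K85}. In normal coordinates at a fixed point, the metric differs from the Euclidean one by $O(|x|^2)$. Using a radial cut-off function on $\delta\leq|x|\leq2\delta$, make it Euclidean for $|x|\leq\delta$. The new metric is invariant, and its curvature is bounded independently of $\delta$. So $\int|W_+|^2$ changes by $O(\delta^4)$.

The inversion $x\mapsto\delta^2x/4|x|^2$ then identifies flat annuli in the two summands, conformally and equivariantly. We obtain an invariant conformal structure on $M$ with
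$$\int_M|W_+|^2\dv=\frac{8\pi^2}{3}A+O(\delta^4).$$
Letting $\delta\to0$ shows that the infimum is $8\pi^2A/3$. The remaining assertions are contained in Lemma \ref{Lem: necessary}.
\end{proof}

\begin{TE}
For an integer $R\geq1$, take as weights all the primitive lattice points in the square $[-R,R]^2$. Consecutive weights are Farey neighbours, so they define a smooth rational surface $M_R$. The fan is centrally symmetric, and Theorem C gives the infimum exactly.

For $R=1$, the surface is diffeomorphic to $\cp^2\#5\overline{\cp}^2$ and $\Area(Q^\circ)=2$. The infimum is $16\pi^2/3$, and it is not attained, since $(1,0)$ is not a vertex of $Q$.

For $R\geq2$, the polygon $Q$ contains $[-(R-1),R-1]^2$, so $\Area(Q^\circ)\leq2/(R-1)^2$. Thus equivariant blow-ups of $S^2\times S^2$ make the infimum arbitrarily small. By Theorem A, they never make it zero.
\end{TE}

\begin{thebibliography}{99}
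\bibitem{AKS62} N. Aronszajn, A. Krzywicki and J. Szarski, \emph{A unique continuation theorem for exterior differential forms on Riemannian manifolds}, Ark. Mat. 4 (1962).
\bibitem{BG92} C. Bavard and \'E. Ghys, \emph{Polygones du plan et poly\`edres hyperboliques}, Geom. Dedicata 43 (1992).
\bibitem{CS04} D. M. J. Calderbank and M. A. Singer, \emph{Einstein metrics and complex singularities}, Invent. Math. 156 (2004).
\bibitem{CS06} D. M. J. Calderbank and M. A. Singer, \emph{Toric self-dual Einstein metrics on compact orbifolds}, Duke Math. J. 133 (2006).
\bibitem{F00} A. Fujiki, \emph{Compact self-dual manifolds with torus actions}, J. Differential Geom. 55 (2000).
\bibitem{GS09} D. T. Gay and M. Symington, \emph{Toric structures on near-symplectic 4-manifolds}, J. Eur. Math. Soc. 11 (2009).
\bibitem{G98} M. J. Gursky, \emph{The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. 148 (1998).
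\bibitem{HS91} A. Haefliger and E. Salem, \emph{Actions of tori on orbifolds}, Ann. Global Anal. Geom. 9 (1991).
\bibitem{J95} D. Joyce, \emph{Explicit construction of self-dual 4-manifolds}, Duke Math. J. 77 (1995).
\bibitem{K85} O. Kobayashi, \emph{On a conformally invariant functional of the space of Riemannian metrics}, J. Math. Soc. Japan 37 (1985).
\bibitem{Lai26} M. Lai, \emph{Normalized Weyl energy and the differential topology of four-manifolds}, arXiv:2611.30761.
\bibitem{L09} C. LeBrun, \emph{Four-manifolds, curvature bounds, and convex geometry}, Progr. Math. 271, Birkh\"auser (2009).
\bibitem{L15} C. LeBrun, \emph{Weyl curvature, del Pezzo surfaces, and almost-K\"ahler geometry}, J. Geom. Anal. 25 (2015); arXiv:1310.0848.
\bibitem{L19} C. LeBrun, \emph{Einstein metrics, harmonic forms, and conformally K\"ahler geometry}, preprint (2019).
\bibitem{L23} C. LeBrun, \emph{Curvature in the balance: the Weyl functional and scalar curvature of 4-manifolds}, Pure Appl. Math. Q. 19 (2023).
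\bibitem{Leg16} E. Legendre, \emph{Toric K\"ahler--Einstein metrics and convex compact polytopes}, J. Geom. Anal. 26 (2016).
\bibitem{Le10} M. Lejmi, \emph{Extremal almost-K\"ahler metrics}, Internat. J. Math. 21 (2010).
\bibitem{MM25} A. Malchiodi and F. Malizia, \emph{Weyl energy and connected sums of four-manifolds}, arXiv:2505.17752.
\bibitem{MM26} A. Malchiodi and F. Malizia, \emph{Decreasing Weyl's energy by connected sums with locally conformally flat manifolds}, arXiv:2604.17547.
\bibitem{M81} P. Melvin, \emph{On 4-manifolds with singular torus actions}, Math. Ann. 256 (1981).
\bibitem{OR70} P. Orlik and F. Raymond, \emph{Actions of the torus on 4-manifolds. I}, Trans. Amer. Math. Soc. 152 (1970).
\bibitem{SZ12} Y. Shi and X. Zhu, \emph{K\"ahler--Ricci solitons on toric Fano orbifolds}, Math. Z. 271 (2012).
\bibitem{WZ04} X.-J. Wang and X. Zhu, \emph{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004).
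\bibitem{W11} D. Wright, \emph{Compact anti-self-dual orbifolds with torus actions}, Selecta Math. 17 (2011); arXiv:0805.2361.
\end{thebibliography}

\end{document}
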